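\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\vv}{\mathsf v}
\newcommand{\ii}{\mathrm i}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}

\title{A trajectorial approach to time-periodicity under detailed balance: reversible stochastic Ising models with periodic laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a stochastic Ising model on $\Z^d$, $d\ge400$, whose measure-valued dynamics has periodic orbits of every sufficiently large minimal period. Its flip rates have finite range, are bounded above and below, and satisfy detailed balance. Jahnel and K\"oppl excluded such orbits for $d\le2$, without assuming translation invariance, and expected a similar result in higher dimensions. Our model, which is not translation invariant, satisfies all their hypotheses apart from the one on $d$. The proof is based on the dissipation of relative entropy with respect to a perturbed, time-dependent Gibbs measure, computed along time-reversed trajectories.

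\medskip\noindent\textit{MSC 2020 subject classifications:} Primary 60K35, 82C22; secondary 60G44, 94A17

\medskip\noindent\textit{Keywords and phrases:} relative entropy dissipation, stochastic Ising model, detailed balance, time-periodic law
\end{abstract}

\section{Introduction}

This paper concerns the long-time behavior of spin systems on $\{-1,1\}^{\Z^d}$ with generator
\begin{equation}\label{gen}
\mathscr L\phi(\sigma)=\sum_x c_x(\sigma)\,\nabla_x\phi(\sigma),\qquad \nabla_x\phi(\sigma):=\phi(\sigma^x)-\phi(\sigma),
\end{equation}
where $\sigma^x$ is $\sigma$ with the spin at $x$ flipped. We assume detailed balance with respect to a Hamiltonian $U$:
\begin{equation}\label{db}
c_x(\sigma)=e^{-\nabla_xU(\sigma)}\,c_x(\sigma^x).
\end{equation}
On a finite set of sites the free energy is then a strict Lyapunov function, so the law of the process cannot oscillate periodically. We ask whether it can do so in infinite volume.

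Holley's free energy argument \cite{Hol71} excludes oscillation when the model and the law are both translation invariant. Without this symmetry, periodic orbits are excluded for $d=1$ by Mountford \cite{Mou95}, even for non-reversible rates. For $d\le2$ they are excluded by Jahnel and K\"oppl \cite{JK23a}, who refine the method of Holley and Stroock \cite{HS77}. They present their theorem as a justification of the principle that only driven systems oscillate, and they state the expectation that a similar result holds for $d\ge3$. The lattice examples of periodic laws in \cite{JKu14,JK24} are non-reversible. The closest reversible example we know of is due to Lammers and Toninelli \cite{LT22}, who find a non-reversible stationary state for an inhomogeneous Ising dynamics on a tree. For deterministic, formally gradient partial differential equations, periodic orbits above dimension two were found by Gallay and Slijep\v cevi\'c \cite{GS01}.

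Our main result, Theorem \ref{main}, shows that the theorem of \cite{JK23a} does not extend to all dimensions. We do not determine the smallest dimension in which it fails, and we make no claim about translation-invariant rates.

Our entropy estimate has a parallel in the trajectorial approach to entropy dissipation \cite{FJ16,KST22}, in the form given by Tschiderer and Yeung \cite{TY21}. They follow, backward in time, a likelihood ratio whose reference measure is a time-dependent Gibbs measure rather than a stationary law. When the potentials of the dynamics and of the reference measure differ by a perturbation $\beta$, the compensator consists of a Fisher information term and an explicit term in $\beta$. We state an analogous decomposition with reference measure $e^{-U+\beta}$, but we choose for $\beta$ an \emph{almost conserved quantity}. Although $\beta$ is large, its gradient vanishes outside rare events. The additional term can then be absorbed, and the law of the process must track a reference measure that is out of equilibrium.

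\subsection{A reversible relay}

The first application is a device that transmits one bit over an arbitrary distance. Its delay is polynomial in the distance, and the strength of its output does not depend on the distance. The device draws free energy from infinity. Its input enters only through the speed at which certain spins are updated. This preserves \eqref{db} and causes no back-reaction on the source of the input.

The construction is reminiscent of Bennett's Brownian clockwork \cite{Ben82}. Its analysis also uses Yau's relative entropy method \cite{Yau91}, canonical paths for Ising boxes \cite{Mar99}, and a crude version of the moving particle argument for exclusion processes (see \cite{Qua06}).

\subsection{From relays to periodic laws}

We then arrange relays on a tree. Each relay estimates the phase of the oscillations produced by its children, which are independent, and transmits a harmonic of that oscillation. Redundancy restores the signal, as in von Neumann's multiplexing \cite{vN56}. The periods grow geometrically with the depth, which leaves time to cross the long edges needed to place the tree in $\Z^d$.

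\subsection{Organization of the paper}

Section \ref{s2} contains the setting and the construction of the relay. Section \ref{s3} states the dissipation estimate, the response of a relay, and the main theorem. The last two are proved in Section \ref{s4}. Two auxiliary lemmas are proved in Section \ref{s5}.

\section{The probabilistic framework}\label{s2}

\subsection{The setting}

\begin{assumptions}\label{ass}
There is $R<\infty$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item $U=\sum_\Lambda U_\Lambda$, where $\Lambda\subset\Z^d$ ranges over sets of diameter at most $R$, the function $U_\Lambda$ depends only on the spins in $\Lambda$, and $|U_\Lambda|\le R$.
\item The rate $c_x$ depends only on spins within distance $R$ of $x$, takes values in $[1/R,R]$, and satisfies \eqref{db}.
\end{enumerate}
\end{assumptions}

These assumptions imply the hypotheses of \cite{JK23a} on the rates and the specification. The closure of \eqref{gen}, defined on local functions, generates a Feller semigroup $(P_t)$, and every Gibbs measure of $U$ is reversible for it \cite[Chapters I and IV]{Lig85}.

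\subsection{Parameters}

The letters $C,c$ denote positive absolute constants. In particular they do not depend on the following parameters. We choose, in this order, a small $\varepsilon>0$, a large $J\ge4/\varepsilon$, an integer $n\ge J/\varepsilon$, and a large integer $k_0$. For $k\ge k_0$ put
\[
N_k:=n2^k,\qquad B_k:=e^{\varepsilon N_k},\qquad m_k:=\lceil e^{\sqrt\varepsilon\,n}\rceil^{2^k},
\]
and let $B:=B_{k_0}$, $m:=m_{k_0}$, $\gamma:=m^{-50}$. Then $m_{k+1}=m_k^2$ and $B_{k+1}=B_k^2$. For the finitely many constants occurring below, the choices can be made so that
\begin{equation}\label{par}
B_k^C\le m_k^{1/10},\qquad e^{-cN_k}\le m_k^{-2000},\qquad e^{J2^k}\le B_k,\qquad e^{C(n+k)}\le B_k .
\end{equation}
We use \eqref{par} without further comment.

\subsection{Rotors and joints}

A \emph{plate} $p$ of width $w$ is a $w\times w$ grid of spins. Its \emph{contacts} are the $2w$ spins of its first and last columns. Its \emph{sign} is the majority sign of the contacts, ties being decided by the top left spin. Let $D_p$ be the number of contacts that differ from this sign.

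A \emph{rotor} $a$ of width $w_a$ consists of $2n$ plates of that width. Its \emph{position} $z_a\in[0,1]^2$ records the fractions of positive plates among the first $n$ and among the last $n$. We call $a$ \emph{clean} if $D_a:=\sum_{p\in a}D_p\le\varepsilon nw_a$.

We give the square the $\ell^1$ distance and parametrize its boundary counterclockwise by arc length $\theta\in\mathbb R$, starting at the origin. The corner $\vv_j$ is at $\theta=j$, and side $j$ runs from $\vv_j$ to $\vv_{j+1}$, with indices modulo $4$. Sides $0,1,2$ are called \emph{input}, \emph{tooth} and \emph{output}. Put
\[
F_j(\theta):=\pm\int_0^\theta\1_{[j,j+1]+4\Z}(\tau)\,d\tau ,
\]
with sign $-$ for $j=0$ and $+$ for $j=1,2$. The function $\chi_j:=e^{2\pi\ii F_j}$ is well defined on the boundary and equals $1$ outside the interior of side $j$. Extend it to an $L$-Lipschitz map from the square to the closed unit disc, with $L$ absolute. Let $h(z)$ be $6L+1$ times the distance from $z$ to the boundary.

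A \emph{joint} $q$ is a set of at most $C$ pairs $(a,j)$, with distinct rotors $a$ and $j\in\{0,1,2\}$. It has a width $w_q$, which equals $w_a$ or $2w_a$ for each of its rotors. Each side of a rotor belongs to at most one joint, and is \emph{free} if it belongs to none. Rotors sharing a joint are neighbors. We write $[a]$ for the set of rotors within graph distance $2$ of $a$.

The \emph{coarse energy} is
\[
E:=n\sum_aw_a\,h(z_a)+n\sum_qw_q\Big|1-\prod_{(a,j)\in q}\chi_j(z_a)\Big| .
\]
The Hamiltonian implements it row by row. Define $z_a^{i,0}$ like $z_a$, but with the sign of each plate replaced by the $i$-th spin of its first column. Define $z_a^{i,1}=z_a^{i,2}$ in the same way with the last column. Set
\begin{equation}\label{ham}
U:=-J\sum_{xy}\sigma_x\sigma_y+n\sum_a\sum_{i\le w_a}h(z_a^{i,0})+n\sum_q\sum_{i\le w_q}\Big|1-\prod_{(a,j)\in q}\chi_j\big(z_a^{\lceil iw_a/w_q\rceil,j}\big)\Big| ,
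\end{equation}
where the first sum runs over the edges of all plates. The following properties are immediate.
\begin{enumerate}[label=(P\arabic*),nosep]
\item One spin flip changes the last two sums in \eqref{ham} by at most $C$.
\item The contribution of a rotor or joint to these sums differs from its contribution to $E$ by at most $C\sum D_a$, summed over the rotors involved.
\item $E$ does not change when a rotor jumps from one corner to another.
\end{enumerate}

\subsection{Cones, links and relays}

We now build networks of rotors and give each joint a weight $\lambda_q\ge0$. A side has the weight of its joint, and weight $0$ if it is free. A rotor is \emph{balanced} if the weight of its input is the sum of the weights of its tooth and output.

\paragraph{The cone.} Let $t_{k_0}:=0$ and $t_k:=m_k$ for $k>k_0$. For $\xi\in[0,1)^{59}$, the \emph{ray} of stage $k$ in direction $\xi$ is the sequence of nodes
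\[
(k,t,\lfloor t\xi\rfloor),\qquad t=t_k,\dots,3m_k^2 .
\]
Each pair of nodes that are consecutive on some ray carries one rotor, of stage $k$ and width $2^k$. Each node with $t<3m_k^2$ is a joint of width $2^k$. It contains the outputs of the rotors ending there and the inputs of those starting there.

Let $\mathcal T_k:=\{2m_k^2+2i:1\le i\le m_k\}$. To each of these rotors $a$ that ends at a node $(k,t,y)$ with $t\in\mathcal T_k$, we attach a further rotor of width $2^k$, its \emph{connector}, which we count in stage $k+1$. The tooth of $a$ and the input of the connector form a joint of width $2^k$ and weight $1/m_{k+1}$. The output of the connector belongs to the joint $(k+1,t/2,\lfloor y/2\rfloor)$. This node lies on the ray in direction $\xi$ whenever $(k,t,y)$ does. All other sides are free.

The joint $(k,t,y)$ has weight $\#\{t'\in\mathcal T_k:t'>t\}/m_{k+1}$, which decreases from $1/m_k$ to $0$ along a ray. Thus every rotor is balanced. Stage $k$ has at most $Cm_k^{120}$ rotors and joints. All rays of stage $k_0$ have the same first rotor, which we call the \emph{terminal}.

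\paragraph{Links.} Let $K>k_0$. Take two copies of the stages $k_0,\dots,K$, with all teeth of stage $K$ free. Identify their corresponding nodes $(K,3m_K^2,y)$ and make these joints. Give all joints $(K,t,y)$ the weight $1/m_K$. The result is a \emph{link} of order $K$. It has two terminals, and all its rotors are balanced.

\paragraph{Relays.} A \emph{relay} of order $(K,K')$ has three parts.
\begin{itemize}[nosep]
\item The \emph{cable} is a link of order $K$, with terminals $\mathsf e$ (entrance) and $\mathsf o$ (outlet).
\item The \emph{battery} is a link of order $K'$, with terminals $\mathsf p$ (pole) and $\mathsf d$ (driver). We delete the input joint of $\mathsf d$.
\item \emph{Chains} $0$ and $1$ each consist of three rotors of stage $k_0$, joined output to input. All their widths are $2^{k_0}$, and the new joints have weight $1/m$. The last output of each chain is added to the input joint of $\mathsf e$. The first input of chain $0$ is added to the input joint of $\mathsf p$, and the first input of chain $1$ is free.
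\end{itemize}
The first rotor of chain $s$ is called \emph{gate} $s$.

\subsection{Perturbed Gibbs measures and dynamics}

Let $\theta_a\in[0,4)$ parametrize a boundary point nearest to $z_a$, chosen by a fixed rule, and let $S_q:=\sum_{(a,j)\in q}F_j(\theta_a)$. For $s\in\{0,1\}$ define a perturbation and a probability measure by
\[
\beta^s:=\gamma\sum_q\lambda_q^s\,\lfloor S_q+\tfrac12\rfloor,\qquad \pi^s\propto e^{-U+\beta^s}.
\]
Here $\lambda^1=\lambda$, while $\lambda^0=\lambda$ on the joints of the battery and $\lambda^0=0$ elsewhere. The only rotors not balanced for $\lambda^s$ are $\mathsf d$ and gate $s$. For a spin $x$ of stage $k$,
\begin{equation}\label{gradb}
|\nabla_x\beta^s|\le C\gamma/m_k .
\end{equation}

Given a \emph{control} $u\in\{0,1\}$, let $\kappa_x:=\gamma$ for the spins of gate $u$, and $\kappa_x:=1$ for all other spins. The relay has the rates
\begin{equation}\label{rates}
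c_x:=\kappa_xe^{-\nabla_xU/2}\quad(x\notin\mathsf d),\qquad c_x:=e^{-\nabla_x(U-\beta^0)/2}=e^{-\nabla_x(U-\beta^1)/2}\quad(x\in\mathsf d).
\end{equation}
Only the driver violates \eqref{db}. In a relay of order $(K,\infty)$, the battery is the whole cone, with terminal $\mathsf p$, and there is no driver.

To \emph{toggle} a rotor at $\vv_0$ or $\vv_1$ means to flip all spins of its first $n$ plates. This interchanges the two corners. Let $\mathsf T$ denote toggling of $\mathsf o$. The \emph{signal} of the relay is the local function
\begin{equation}\label{signal}
g:=\big(\1\{z_{\mathsf o}=\vv_0\}-\1\{z_{\mathsf o}=\vv_1\}\big)\min\big(1,e^{U-U\circ\mathsf T}\big).
\end{equation}

\section{Main results}\label{s3}

\subsection{Trajectorial dissipation of a perturbed relative entropy}

Consider a chain $(X_t)$ on finitely many spins, with positive flip rates $c_x$ and positive marginals $\nu_t$. Let $\pi$ be any positive probability measure, and define
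\[
e^{\alpha_x(\sigma)}:=\frac{\pi(\sigma^x)c_x(\sigma^x)}{\pi(\sigma)c_x(\sigma)},\qquad \ell_t:=\frac{\nu_t}{\pi},\qquad r_{t,x}(\sigma):=\frac{\ell_t(\sigma^x)}{\ell_t(\sigma)} .
\]
The next statement is a jump analogue of the perturbed decomposition in \cite{TY21}. For stationary $\pi$ see also \cite{KMS21,JK23b}.

\begin{proposition}\label{traj}
Fix $T>0$. The process $\log\ell_{T-\tau}(X_{T-\tau})-\int_{T-\tau}^T\Gamma_t(X_t)\,dt$, $0\le\tau\le T$, is a martingale in the backward filtration, where
\[
\Gamma_t:=\sum_xc_xe^{\alpha_x}\big(r_{t,x}\log r_{t,x}-r_{t,x}+1\big)-\sum_xc_x(e^{\alpha_x}-1).
\]
If $|\alpha_x|\le1$ for all $x$, the relative entropy $H(\nu_t|\pi):=\nu_t(\log\ell_t)$ satisfies
\begin{equation}\label{diss}
\frac d{dt}H(\nu_t|\pi)\le-\frac12\sum_x\pi\big(c_x(\nabla_x\sqrt{\ell_t})^2\big)+C\sum_x\nu_t(c_x\alpha_x^2).
\end{equation}
\end{proposition}

\begin{proof}
The reversed chain has rates $c_xe^{\alpha_x}r_{t,x}$, and the forward equation reads $\partial_t\log\ell_t=\sum_xc_x(e^{\alpha_x}r_{t,x}-1)$. Dynkin's formula gives the first assertion, and hence $\frac d{dt}H(\nu_t|\pi)=-\nu_t(\Gamma_t)$.

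Put $f=\sqrt{\ell_t}$. By $r\log r-r+1\ge(\sqrt r-1)^2$ and the substitution $\sigma\mapsto\sigma^x$, the first sum in $\Gamma_t$ has mean at least $\sum_x\pi(c_x(\nabla_xf)^2)$. The same substitution and Young's inequality give
\[
\nu_t\big(c_x(e^{\alpha_x}-1)\big)=\tfrac12\pi\big(c_x(1-e^{\alpha_x})\nabla_x(f^2)\big)\le\tfrac12\pi\big(c_x(\nabla_xf)^2\big)+C\nu_t(c_x\alpha_x^2).\qedhere
\]
\end{proof}

\subsection{The response of a relay}

\begin{theorem}\label{relay}
Consider a relay of finite order $(K,K')$. Let $0<\omega\le\gamma^3m_K^{-122}$ and $s(t):=\1\{\cos\omega t>0\}$. Let $(u_t)$ be a random, piecewise constant control with
\begin{equation}\label{ctrl}
\limsup_{T\to\infty}\frac1T\int_0^T\mathbb P(u_t\ne s(t))\,dt\le\gamma^2 .
\end{equation}
Conditionally on the whole path $(u_t)$, let $(X_t)$ start from $\pi^1$ and evolve with the rates \eqref{rates}. Then
\[
\liminf_{T\to\infty}\frac1T\int_0^T\E[g(X_t)]\cos\omega t\,dt\ \ge\ A_0:=\frac{\gamma}{4m^2}.
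\]
\end{theorem}

The essential point is that $A_0$ does not depend on $K$, $K'$ or $\omega$.

\subsection{Time-periodic laws}

\begin{theorem}\label{main}
For every $d\ge400$ there are a spin system on $\Z^d$ satisfying Assumptions \ref{ass} and a local function $g$ with the following property. For each $\omega\in(0,m^{-400}]$ there are a probability measure $\nu$ and real constants $\bar g$ and $A\ge A_0$ such that
\[
\nu P_{2\pi/\omega}=\nu\qquad\text{and}\qquad \nu P_t(g)=\bar g+A\cos\omega t\quad\text{for all }t\ge0 .
\]
In particular, the orbit $(\nu P_t)$ has minimal period $2\pi/\omega$.
\end{theorem}

\section{Proofs of the main results}\label{s4}

In Subsections \ref{moves}--\ref{transport} we fix a relay of finite order, $s\in\{0,1\}$, and an \emph{arbitrary} probability measure $\nu$. We write $\pi=\pi^s$ and $f=\sqrt{\nu/\pi}$, and $\|\cdot\|$ is the norm of $L^2(\pi)$. The local Fisher informations are
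\[
I_x:=\|\nabla_xf\|^2,\qquad I_{[a]}:=\sum_{b\in[a]}\sum_{x\in b}I_x .
\]
For a set $S$ of plates, $\sigma^S$ is obtained by flipping all their spins. This preserves every $D_p$ and the first sum in \eqref{ham}. The following lemma is proved in Subsection \ref{pfplate}.

\begin{lemma}\label{plate}
For a rotor $a$ of stage $k$ and a plate $p$ of $a$,
\[
\|f(\cdot^{\{p\}})-f\|^2\le B_k^CI_{[a]},\qquad \nu\big(\text{some rotor of }[a]\text{ is not clean}\big)\le m_k^{-1500}+B_k^CI_{[a]} .
\]
\end{lemma}

\subsection{Local moves}\label{moves}

Flipping one plate moves a rotor by $1/n$ in a coordinate direction. We use three kinds of motion.

\emph{Pushing.} Move $a$ straight to the boundary point $\theta_a$. Each flip lowers its own term in $E$ by $(6L+1)w_a$ and raises each of at most three joint terms by at most $2Lw_a$. So each flip lowers $E$ by at least $w_a$.

\emph{Handshakes.} Two rotors at corners traverse their sides in a common joint. They take alternate steps, in directions for which the changes of their functions $F_j$ cancel. Whatever the other rotors' positions, $E$ stays within $Cw_a$ of its initial value and returns to it. A free side can be traversed alone, without changing $E$.

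\emph{Parking.} Suppose all rotors of a joint $q$ are on the boundary. Then $q$ contributes $2nw_q|\sin\pi S_q|$ to $E$, and $S_q\in\frac1n\Z$. Call a rotor \emph{engaged} in $q$ if it lies in the interior of its side in $q$. Moving it along that side affects no other term of $E$.

As long as $S_q\notin\Z$, some rotor is engaged, and we move it one step so as to bring $S_q$ closer to $\Z$. This lowers the contribution of $q$ monotonically to zero. If a rotor is still engaged, then at least two are. We move two of them in cancelling pairs of steps until one reaches a corner, and repeat. In the end all rotors that were engaged are at corners.

\begin{lemma}\label{park}
For each $\sigma$ there are configurations $\sigma[W]$, indexed by sets $W$ of rotors, with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item In $\sigma[W]$ each $a\in W$ is at a corner, which does not depend on $W$. Moreover $E(\sigma[W])\le E(\sigma)$.
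\item If all rotors of $W$ are at corners in $\sigma$, then $\sigma[W]=\sigma$.
\item One can pass from $\sigma[W]$ to $\sigma[W\cup\{a\}]$ by flipping, one at a time, plates of rotors that are outside $W$ and within distance $1$ of $a$, keeping $E\le E(\sigma)+Cw_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a way of pushing each rotor, and consider the configuration in which all have been pushed. Group together the rotors engaged in the same joint. Every other rotor forms a group by itself.

To treat a group of the first kind, push those rotors of its joint that have not yet been pushed, and apply a fixed parking sequence. To treat a group of the second kind, push its rotor if necessary and, if it is then inside a free side, move it to a fixed corner of that side. Let $\sigma[W]$ result from treating the groups that meet $W$.

A pushed rotor contributes the factor $1$ to every joint other than that of its group, before, during and after its own treatment. Hence each parking sequence has the effect on $E$ described above, in whatever order the groups are treated. The assertions follow.
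\end{proof}

We refer to (iii) as \emph{adding} $a$ to $W$, and to its reverse as \emph{removing} $a$. By (P3), both keep the same energies if the other rotors of $W$ have meanwhile been moved to different corners.

We next turn paths into estimates. Suppose each $\sigma$ in an event $A$ is assigned a sequence $\emptyset=S_0,S_1,\dots,S_l$ of sets of plates, and write $\Phi\sigma:=\sigma^{S_l}$. We call the paths \emph{admissible at stage $k$} if, for every $i$,
\begin{itemize}[nosep]
\item $S_i$ meets at most $C$ rotors, all of stage at most $k+1$;
\item these rotors and their neighbors are clean;
\item $E(\sigma^{S_i})\le E(\sigma)+C2^k$.
\end{itemize}
By (P2) we then have
\begin{equation}\label{ratio}
\pi(\sigma)\le B_k^Ce^{E(\sigma^{S_i})-E(\sigma)}\pi(\sigma^{S_i})\le B_k^{C}\pi(\sigma^{S_i}).
\end{equation}
Erase loops, so that a path uses each step $(S,S')$ at most once. The triangle inequality and the bijections $\sigma\mapsto\sigma^S$ give
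\begin{equation}\label{path}
\|\1_A(f\circ\Phi-f)\|\le B_k^C\sum_{(S,S')}\big\|\1_{A(S,S')}\big(f(\cdot^{S\triangle S'})-f\big)\big\| ,
\end{equation}
where $A(S,S')$ is the set of $\sigma^S$ such that the path of $\sigma\in A$ uses the step $(S,S')$.

Suppose in particular that $a$ has stage $k$, that every step flips one plate within distance $1$ of $a$, and that $E(\Phi\sigma)\le E(\sigma)-\Delta$. There are then at most $e^{Cn}$ possible steps and sets $S_l$. Using $f^2\le2(f\circ\Phi)^2+2(f\circ\Phi-f)^2$ together with \eqref{ratio}, \eqref{path} and Lemma \ref{plate}, we get
\begin{equation}\label{local}
\nu(A)\le B_k^Ce^{-\Delta}\nu(\Phi A)+B_k^CI_{[a]} .
\end{equation}

\subsection{Almost conservation of the perturbation}

\begin{lemma}\label{leak}
If $a$ has stage $k$ and is balanced for $\lambda^s$, then for every spin $x$ of $a$,
\[
\nu(\nabla_x\beta^s\ne0)\le m_k^{-1000}+B_k^CI_{[a]} .
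\]
\end{lemma}

\begin{proof}
We claim that $\nabla_x\beta^s\ne0$ implies one of the following:
\begin{enumerate}[label=(\alph*),nosep]
\item $z_a$ is at distance at least $1/100$ from the boundary;
\item $\operatorname{dist}(S_q,\Z)\ge1/4$ for some joint $q$ of $a$.
\end{enumerate}
Since $a$ is balanced, the formula for $\beta^s$ is unchanged when $\theta_a$ is shifted by a multiple of $4$. If (a) fails, flipping $x$ changes $\theta_a$ by less than $1/4$ modulo $4$. After a suitable shift, each $S_q$ therefore changes by less than $1/4$. If (b) also fails, no $\lfloor S_q+\frac12\rfloor$ changes. This proves the claim.

In case (a), push $a$. In case (b), push all rotors of $q$, after which $q$ contributes at least $\sqrt2\,nw_q$ to $E$, and then lower this contribution to zero by parking. In both cases $E$ decreases monotonically by at least $cN_k$. Apply \eqref{local} on the event that all rotors of $[a]$ are clean, and Lemma \ref{plate} on its complement.
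\end{proof}

\subsection{Transport across a link}\label{transport}

Consider the cable or the battery, and denote its order by $K$ in this subsection. The \emph{route} $\mathcal R(\xi)$ consists of the rotors on the rays in direction $\xi$, in all stages of both copies, and their connectors. Let $G(\xi)$ be the event that $[a]$ contains only clean rotors for every $a\in\mathcal R(\xi)$. This event is invariant under flips of plates.

The \emph{heads} of stage $k$ are the connectors of stage $k$ on the route if $k>k_0$, and the two terminals if $k=k_0$. Let $b,b'$ be heads of stage $k$ in different copies, with $b$ at $\vv_1$ and $b'$ at $\vv_0$. The \emph{exchange} $\mathsf T_{bb'}$ toggles both. Put
\[
\cW_k(\xi):=\max_{b,b'}\big\|\1_{G(\xi)}\1\{z_b=\vv_1,\ z_{b'}=\vv_0\}\,(f\circ\mathsf T_{bb'}-f)\big\| .
\]

\begin{lemma}\label{link}
Let $I$ be the sum of $I_x$ over the spins of all rotors within distance $2$ of the link. For uniformly distributed $\xi$,
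\[
\E_\xi\,\cW_{k_0}(\xi)\le m^{14}\sqrt I,\qquad \E_\xi\,\nu(G(\xi)^c)\le m^{-900}+\sqrt{mI}.
\]
\end{lemma}

\begin{proof}
Let $Y_k(\xi)$ be the sum of $I_{[a]}$ over the rotors $a$ of stage $k$ on the route, and let $\cW_{K+1}:=0$. We first show that
\begin{equation}\label{rec}
\cW_k\le m_k^{13}\big(\sqrt{Y_k}+\cW_{k+1}\big).
\end{equation}
Fix $b,b'$ and a configuration $\sigma\in G(\xi)$ with $b$ at $\vv_1$ and $b'$ at $\vv_0$. We construct an admissible path from $\sigma$ to $\mathsf T_{bb'}\sigma$.

\emph{Step 1: one copy.} Let $a_0=b$, and let $a_1,\dots,a_l$ be the rotors that follow it on the ray of stage $k$. We move $a_0$ along $\vv_1\to\vv_2\to\vv_3\to\vv_0$. Each other $a_i$ makes one full counterclockwise turn, starting from its corner in Lemma \ref{park}. Note that a corner determines the signs of all plates of a rotor, so a full turn restores all its spins.

For $i\le l$ let $e_i$ be the handshake between the output of $a_{i-1}$ and the input of $a_i$. Let $e_{l+1}$ be the traversal of the output of $a_l$. The starting corner of $a_i$ prescribes which of $e_i,e_{i+1}$ comes first. Split $\{1,\dots,l+1\}$ into the maximal intervals within which $e_{i+1}$ must precede $e_i$. Treat these intervals from left to right, and each of them from right to left. This respects all prescriptions. A rotor traverses its sides $1$ and $3$ as required, immediately before one of its operations $e_i$ or immediately after its last one.

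We start with $W=\{b,b'\}$. A rotor is added to $W$ just before it begins its turn, and removed as soon as the turn is complete. While $e_i$ is being treated within the interval $[i_1,i_2]$, the only rotors $a_j$ in $W$ are among
\begin{equation}\label{five}
a_0,\quad a_{i_1-1},\quad a_{i-1},\quad a_i,\quad a_{i_2}.
\end{equation}

\emph{Step 2: matching the copies.} In the other copy we use the same procedure clockwise, so that $b'$ moves from $\vv_0$ to $\vv_1$. It remains to carry out those traversals of teeth and last outputs that are not free.

If $k=K$, all teeth are free and the two last outputs lie in a common joint. We pause each procedure when it reaches this side, and perform the two traversals as a handshake.

If $k<K$, the last outputs are free, and each procedure meets exactly $m_k$ teeth that are not free. We pause each procedure at its next such tooth, and add the two connectors to $W$. Using their free sides, we bring each connector to $\vv_0$ or $\vv_1$. Three operations are then performed:
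\begin{itemize}[nosep]
\item the counterclockwise tooth handshake, which takes its connector from $\vv_0$ to $\vv_1$;
\item the clockwise tooth handshake, which takes its connector from $\vv_1$ to $\vv_0$;
\item the exchange of stage $k+1$, which has the opposite effect on both connectors.
\end{itemize}
A handshake is done before the exchange if its connector is at the corner it requires, and after the exchange otherwise. Both connectors end where they began. We return them to their corners of Lemma \ref{park}, remove them from $W$, and continue.

\emph{Step 3: the estimate.} The path ends at $\mathsf T_{bb'}\sigma$. It is admissible by (P3), Lemma \ref{park} and the definition of $G(\xi)$. Each step is either a flip of one plate, within distance $2$ of a rotor of stage $k$ on the route, or an exchange of stage $k+1$ at a configuration in $G(\xi)$. By \eqref{five}, the rotors met by $S$ and $S'$ in any step lie in a set of at most $C$ rotors determined by six indices of size at most $3m_k^2+1$. Hence at most $e^{Cn}m_k^{12}$ different steps occur. Now \eqref{rec} follows from \eqref{path} and the single-plate estimate \eqref{gap} underlying Lemma \ref{plate}.

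\emph{Step 4: averaging.} A node with $t\ge1$ lies on the ray in direction $\xi$ with probability at most $t^{-59}$. Thus a rotor of stage $k>k_0$ is on the route with probability at most $m_k^{-59}$, and $\E_\xi Y_k\le Cm_k^{-59}I$. Also $Y_{k_0}\le CI$. Since $\prod_{j=k_0}^km_j\le m_k^2$, iterating \eqref{rec} gives
\[
\E_\xi\cW_{k_0}\le C\Big(m^{13}+\sum_{k>k_0}m_k^{26-29}\Big)\sqrt I\le m^{14}\sqrt I .
\]
The route has at most $Cm_k^2$ rotors of stage $k$. So Lemma \ref{plate} gives
\[
\E_\xi\nu(G(\xi)^c)\le\sum_k\big(Cm_k^{-1498}+B_k^C\E_\xi Y_k\big)\le m^{-900}+mI .
\]
As the left side is at most $1$, we may replace $mI$ by its square root.
\end{proof}

\subsection{The proof of Theorem \ref{relay}}

For a given control $u$, define the weighted Fisher information $\cI:=\sum_x\kappa_xI_x$.

\emph{Step 1: small Fisher information determines the signal.} We claim that, if $u=s$, then every $\nu$ satisfies
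\begin{equation}\label{resp}
\nu(g)\le\eta\ \text{ for }s=0,\qquad \nu(g)\ge\gamma m^{-2}-\eta\ \text{ for }s=1,\qquad \eta:=m^{16}\sqrt{\cI}+m^{-800}.
\end{equation}
Form a list of rotors as follows. It begins with $\mathsf o,\mathsf e$ and the three rotors of chain $1-s$ in reverse order. If $s=1$, it continues with $\mathsf p,\mathsf d$. The last rotor of the list has a free input. We use the cable and, if $s=1$, the battery. Gate $s$ is at distance at least $3$ from the list and from the links used, so every $I_x$ occurring below has $\kappa_x=1$. Let $G$ be the event that $G(\xi)$ holds for the links used and that $[a]$ is clean for all $a$ in the list.

Let $\sigma\in G$ have $\mathsf o$ at $\vv_1$, and add all rotors of the list to $W$. Call such a rotor \emph{full} at $\vv_1,\vv_2$ and \emph{empty} at $\vv_3,\vv_0$. Corners of the same kind are joined by free sides. For each consecutive pair in the list, a handshake or an exchange of terminals turns (full, empty) into (empty, full). The last rotor can be emptied through its free input.

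Perform each of these operations once. Each rotor other than $\mathsf o$ prescribes the order of its two operations, and these prescriptions are compatible because the list has no cycle. Finally return all rotors except $\mathsf o$ to their starting corners and remove them from $W$. This is an admissible path from $\sigma$ to $\mathsf T\sigma$, with at most $e^{Cn}$ possible steps. By \eqref{path} and Lemmas \ref{plate} and \ref{link},
\[
\E_\xi\mathcal V\le m^{15}\sqrt{\cI},\qquad\text{where}\quad\mathcal V:=\|\1_G\1\{z_{\mathsf o}=\vv_1\}(f\circ\mathsf T-f)\| .
\]

Toggling $\mathsf o$ from $\vv_0$ to $\vv_1$ lowers $\beta^s$ by $\vartheta:=s\gamma/m$. So \eqref{signal} gives $\pi(\mathsf T\sigma)|g(\mathsf T\sigma)|=e^{-\vartheta}\pi(\sigma)g(\sigma)$ when $z_{\mathsf o}=\vv_0$. With $\tilde g:=g-\tanh(\vartheta/2)|g|$, it follows that
\[
\nu(\1_G\tilde g)=\frac2{1+e^\vartheta}\sum_{\sigma\in G,\ z_{\mathsf o}=\vv_0}\pi(\sigma)g(\sigma)\big(f(\sigma)^2-f(\mathsf T\sigma)^2\big).
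\]
By the Cauchy--Schwarz inequality, this is at most $C\mathcal V$ in absolute value. Adding $2\nu(G^c)$ and averaging over $\xi$ yields $|\nu(\tilde g)|\le\eta$. This settles the case $s=0$.

For $s=1$ we may assume $\cI\le m^{-30}$, since \eqref{resp} is trivial otherwise. Then $[\mathsf o]$ is clean with $\nu$-probability at least $1/2$. On this event, bring $\mathsf o$ to $\vv_0$ or $\vv_1$ by Lemma \ref{park} and a free side. At the endpoint, $|g|\ge B^{-C}$ by (P2) and (P3). So \eqref{local} with $\Delta=0$ gives $\nu(|g|)\ge B^{-C}$. Hence $\tanh(\vartheta/2)\nu(|g|)\ge\gamma m^{-2}$, and \eqref{resp} is proved.

\emph{Step 2: the Fisher information is small.} Condition on the control path. Let $\nu_t$ be the conditional law of $X_t$, let $H_t:=H(\nu_t|\pi^{s(t)})$, and let $\cI_t$ be the corresponding weighted Fisher information.

Between the jumps of $s$ and $u$ we apply Proposition \ref{traj}. Here $\alpha_x=0$ on $\mathsf d$ and $\alpha_x=\nabla_x\beta^s$ elsewhere, and $B^{-1}\le c_x/\kappa_x\le B$. By \eqref{gradb} and Lemma \ref{leak}, the balanced rotors contribute to the last term of \eqref{diss} at most
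\[
\sum_k\ \sum_{a\text{ of stage }k}B_k^C\gamma^2m_k^{-2}\big(m_k^{-1000}+I_{[a]}\big)\le\gamma^3+\gamma^2\sum_xI_x\le\gamma^3+\gamma\cI_t .
\]
Gate $s$ contributes at most $\gamma^3$ if $u=s$, and at most $\gamma^2$ otherwise. Since $1/(2B)-\gamma\ge1/m$, we obtain
\[
\frac d{dt}H_t\le-\frac{\cI_t}m+2\gamma^3+\gamma^2\1\{u_t\ne s(t)\}.
\]
At a jump of $s$, the entropy increases by at most $2\|\beta^1-\beta^0\|_\infty\le m_K^{122}$. This bound involves only the cable and the chains, so it does not depend on $K'$. There are at most $1+\omega T$ such jumps in $[0,T]$. As $H_0=0$ and $H_T\ge0$, the hypotheses on $\omega$ and $u$ give
\begin{equation}\label{avg}
\limsup_{T\to\infty}\frac1T\int_0^T\E\,\cI_t\,dt\le4m\gamma^3 .
\end{equation}

\emph{Step 3: conclusion.} By \eqref{resp} and $|g|\le1$,
\[
\nu_t(g)\cos\omega t\ge\gamma m^{-2}(\cos\omega t)_+-m^{16}\sqrt{\cI_t}-m^{-800}-2\cdot\1\{u_t\ne s(t)\}.
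\]
Take expectations and time averages. By \eqref{ctrl}, \eqref{avg} and Jensen's inequality, the lower limit is at least $\gamma m^{-2}/\pi-2\gamma m^{-17/2}-m^{-800}-2\gamma^2\ge A_0$. \qed

\subsection{The proof of Theorem \ref{main}}

\emph{The model.} Let $r$ be a large integer, depending only on $m$, and put $M:=r^{300}$ and $\rho:=r^{125}$. Let $K_j$ be the least $K>k_0$ with $m_K^2\ge r^j$. Then $m_{K_j}\le m^2r^j$.

At each vertex of depth $j\ge0$ of the rooted $M$-ary tree, place a relay of order $(K_j,\infty)$. If $g_1,\dots,g_M$ are the current signals of its children, its control is
\begin{equation}\label{u}
u:=\1\{\Re(Z^\rho)>0\},\qquad Z:=\sum_{l=1}^Me^{-2\pi\ii l/M}g_l .
\end{equation}
Let $U$ be the sum of the Hamiltonians of all relays. The rates are $\kappa_xe^{-\nabla_xU/2}$, where $\kappa_x\in\{\gamma,1\}$ does not depend on $\sigma_x$. They therefore satisfy \eqref{db}, and by (P1) they are bounded above and below. The next lemma is proved in Subsection \ref{pfemb}.

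\begin{lemma}\label{emb}
The spins can be placed at distinct sites of $\Z^{361}$ so that the terms of $U$ and the rates have uniformly bounded range.
\end{lemma}

Let the unused sites of $\Z^d\supset\Z^{361}$ flip independently at rate $1$. Then Assumptions \ref{ass} hold. Fix $\omega\le m^{-400}$ and put $\omega_j:=\omega\rho^{-j}$. Then $\omega_jm_{K_j}^{122}\le\omega m^{244}\le\gamma^3$, as required in Theorem \ref{relay}.

\emph{Truncated systems.} Fix $K'>k_0$. Keep only the vertices of depth at most $K'$, and give all batteries the order $K'$. Control each relay of depth $K'$ by $\1\{\cos\varphi>0\}$, where $\varphi$ is an angle of its own that rotates at speed $\omega_{K'}$. A vertex together with its descendants then evolves autonomously, as a Feller process on a compact space.

We show by downward induction on the depth $j$ that this process has an orbit of probability measures of the form
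\begin{equation}\label{orbit}
\nu_t=\nu^0+\Re(e^{\ii\omega_jt}\nu^1),\qquad \nu^1(g)\in[A_0,\infty),
\end{equation}
where $\nu^1$ is a complex measure and $g$ is the signal of the top relay.

We first arrange \eqref{ctrl}. For $j=K'$, start the angle at $0$; then $u_t=s(t)$. For $j<K'$, let $(\nu'_t)$ be the orbit at depth $j+1$, with $\nu'_t(g)=\bar g+A\cos\omega_{j+1}t$ and $A\ge A_0$. Start the $M$ subtrees independently, the $l$-th one from $\nu'_{2\pi l/(M\omega_{j+1})}$. They remain independent, and they are not affected by the top relay. Consequently
\[
\E Z_t=\tfrac12AMe^{\ii\omega_{j+1}t},\qquad \E|Z_t-\E Z_t|^2\le M .
\]
By Chebyshev's inequality, $|Z_t/\E Z_t-1|\le r^{-130}$ except with probability at most $4A_0^{-2}r^{-40}$. In that case the argument of $Z_t^\rho$ is within $2r^{-5}$ of $\omega_jt$. So $u_t=\1\{\cos\omega_jt>0\}$, unless $|\cos\omega_jt|\le2r^{-5}$. Hence \eqref{ctrl} holds if $r$ is large, uniformly in $j$, $K'$ and $\omega$.

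Start the top relay independently from $\pi^1$, and let $\mu_t$ be the law at time $t$ of the vertex and its descendants. Along a suitable sequence $T\to\infty$, the weak limits
\[
\nu^0:=\lim\frac1T\int_0^T\mu_\tau\,d\tau,\qquad \nu^1:=\lim\frac1T\int_0^Te^{-\ii\omega_j\tau}\mu_\tau\,d\tau
\]
exist. By the Feller property, the evolution over time $t$ fixes $\nu^0$ and multiplies $\nu^1$ by $e^{\ii\omega_jt}$. The measure $\nu^0+\Re(e^{\ii\omega_jt}\nu^1)$ is a limit of averages of $\mu_\tau$ with the weights $1+\cos\omega_j(t-\tau)\ge0$, so it is a probability measure. Theorem \ref{relay} gives $|\nu^1(g)|\ge A_0$, and a time shift makes $\nu^1(g)$ positive. This proves \eqref{orbit}.

\emph{The limit.} Take \eqref{orbit} at the root. Keep the spins of the cables, of the chains, and of the stages below $K'$ in the copy containing $\mathsf p$ of each battery. These are spins of the infinite model. Fill all other sites of $\Z^d$ with independent uniform signs.

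For any fixed site of a relay, the truncated and infinite models have the same rate once $K'$ is large. Thus every local function $\phi$ satisfies, for large $K'$,
\[
\nu^0(\mathscr L\phi)=0,\qquad \nu^1(\mathscr L\phi)=\ii\omega\,\nu^1(\phi).
\]
Pass to weak limits along a subsequence $K'\to\infty$. The limits satisfy these identities for all local $\phi$, and $\nu^1(g)\ge A_0$. Since the local functions form a core, $\nu^0P_t=\nu^0$ and $\nu^1P_t=e^{\ii\omega t}\nu^1$. The probability measure $\nu:=\nu^0+\Re\nu^1$ has the asserted properties. \qed

\section{Proofs of auxiliary results}\label{s5}

\subsection{Proof of Lemma \ref{plate}}\label{pfplate}

Let $p$ be a plate of stage $k$ and width $w$. Let $\Pi_p$ denote conditional expectation under $\pi$, given all spins outside $p$. We first show that
\begin{equation}\label{gap}
\|f(\cdot^{\{p\}})-f\|^2+\|\Pi_pf-f\|^2\le B_k^C\sum_{x\in p}I_x .
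\end{equation}
By (P1), the conditional law of the plate is within a factor $e^{Cw}$ of the Ising measure with coupling $J$ and free boundary conditions. Order the sites lexicographically. An initial segment has at most $w+1$ boundary edges. Flipping it therefore changes the conditional weight by a factor of at most $e^{CJw}$. Swapping it between two independent copies changes their product weight by at most such a factor. Both operations are bijections. Telescoping over the initial segments and applying the Cauchy--Schwarz inequality gives \eqref{gap}, with constant $w^2e^{CJw}\le B_k^C$. This contains the first assertion of the lemma.

Next we prove the Peierls bound
\begin{equation}\label{pei}
\Pi_pe^{JD_p}\le e^w .
\end{equation}
Condition also on the sign of $p$, which fixes $\beta^s$. The edges with disagreeing endpoints form an even subgraph of the planar dual. Let $\mathcal C$ be the edge set of its component containing the outer vertex. Then $\mathcal C$ is itself the set of disagreeing edges of a configuration $\tau$, unique up to a global sign. The product $\sigma\tau$ is constant on the boundary of the plate.

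We have $D_p\le|\mathcal C|$. This is clear if $|\mathcal C|\ge w$, since $D_p\le w$. Otherwise $\tau$ is constant on some column. Each contact at which $\tau$ has the other value is separated from that column by its own edge of $\mathcal C$ in the same row, and the bound follows.

Replace $\sigma$ by $\pm\sigma\tau$, choosing the sign so that the sign of $p$ is preserved. For given $\mathcal C$ this map is injective. It changes $D_p$ contacts and lowers $U$ by at least $(2J-C)|\mathcal C|$. Hence the conditional expectation of $e^{JD_p}$ is at most $\sum_{\mathcal C}\zeta^{|\mathcal C|}$, where $\zeta:=e^{-(J-C)}\le1/7$. Each possible $\mathcal C$ splits into edge-disjoint excursions from the outer vertex. Their first edges are distinct and chosen among at most $4w$ edges, and each later step has at most three choices. The sum is therefore at most $(1+\zeta/(1-3\zeta))^{4w}\le e^w$, which proves \eqref{pei}.

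Now let $b$ be a rotor of stage $k$, with plates $1,\dots,2n$, and let $A$ be the event that $b$ is not clean. Put $f':=\Pi_{2n}\cdots\Pi_1f$. Then $\|f-f'\|\le\sum_p\|f-\Pi_pf\|$. By Jensen's inequality, self-adjointness and \eqref{pei},
\[
\|\1_Af'\|^2\le\nu(\Pi_1\cdots\Pi_{2n}\1_A)\le e^{2nw_b-J\varepsilon nw_b}\le e^{-N_k}.
\]
With \eqref{gap}, this gives $\nu(A)\le2e^{-N_k}+B_k^C\sum_{x\in b}I_x$. Finally sum over $b\in[a]$. The stages of these rotors differ from that of $a$ by at most one, so the second assertion follows. \qed

\subsection{Proof of Lemma \ref{emb}}\label{pfemb}

Call a map from spins to a lattice \emph{regular} if its fibers have bounded size and any two spins occurring in the same term of $U$, or in the same rate, have images at bounded distance. The bounds may depend on $n$, $k_0$ and $r$. A regular map can be made injective by dilating the lattice and spreading out each fiber. So it suffices to find a regular map to $\Z^{301}\times\Z^{60}$.

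\emph{The cone.} Place the node $(k,t,y)$ at $2^k(t+1,y)\in\Z^{60}$. Place a joint containing a tooth at the end node of the rotor to which the tooth belongs. A rotor of width $w$ then runs from a point $P$ of width $w$ to a point $P'$ of width $w'\in\{w,2w\}$. For connectors as well as for rotors on rays, $(P'-P)_1=w$ and $|P'-P|_\infty\le w$. With $\mathbf e_2$ the second unit vector, send the spin in column $j$ and row $i$ of each plate to the integer part of
\[
(1-j/w)\,(P+i\,\mathbf e_2)+(j/w)\,\big(P'+i(w'/w)\,\mathbf e_2\big).
\]
This map is injective and uniformly Lipschitz on each plate. The spins in the $i$-th term of a joint located at $P$ land within bounded distance of $P+i\mathbf e_2$. Each lattice point is covered by boundedly many rotors of any one stage. Stages $k$ and $k'\ge k+2$ occupy disjoint ranges of the first coordinate. Hence the map is regular.

Use this map for the battery and for both copies in the cable, and send the chains to the origin. We obtain a map $\psi$ from each relay to $\Z^{60}$, regular for the terms of $U$ uniformly in the order.

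\emph{The tree.} Label the vertices of depth $j$ by $y\in\{0,\dots,r^j-1\}^{300}$, so that the parent of $y$ is $\lfloor y/r\rfloor$. Place such a vertex at $(r^j,y)\in\Z^{301}$. For $j\ge1$, the points $(i,\lfloor iy/r^j\rfloor)$, with $i$ decreasing from $r^j$ to $r^{j-1}$, form a path $Q_0,\dots,Q_l$ from the vertex to its parent. It has bounded steps and $l\le r^j$. For the root take $l=0$. Each lattice point lies on at most $2(r+1)^{300}$ of these paths.

Send a spin $x$ of the relay at this vertex to $(Q_i,\psi(x))$, where
\begin{itemize}[nosep]
\item $i=0$ for the battery and the chains;
\item $i=\min(\psi(x)_1,l)$ for the copy in the cable that contains $\mathsf e$;
\item $i=l$ for the copy in the cable that contains $\mathsf o$.
\end{itemize}
The two copies meet where $\psi(x)_1\ge m_{K_j}^2\ge l$, so the terms of $U$ have bounded range. The spins that determine the signal lie within bounded distance of $(Q_l,0)$, which is the location of the parent's gates. So the controls \eqref{u} have bounded range as well, and the map is regular. \qed

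\end{document}
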